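\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\f{\varphi}
\def\D{\mathcal{D}}

\begin{document}
\title{\textbf{Distance in the curve graph is NP-complete}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that geodesics in the curve graph of a closed surface of genus $11m+3$ can simulate any nondeterministic program on $m$ bits. As an application, deciding whether two curves lie within a given distance is NP-complete when the surface is part of the input. Under the Exponential Time Hypothesis it requires time exponential in the genus. It also follows that stable lengths of pseudo-Anosov maps are NP-hard to compute, and that every family of geodesics, tight or not, has exponentially large slices. As an extension, we show that computing the Hempel distance of a Heegaard splitting is NP-hard.
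\end{abstract}

\section{\textbf{Introduction}}

Let $S=S_g$ be a closed orientable surface of genus $g\geq 2$. By a curve we mean an isotopy class of essential simple closed curves. The vertices of the curve graph $C(S)$ are the curves, and two distinct curves span an edge of length one when they have disjoint representatives. We write $d_S$ for the resulting metric, $N_r(x)$ for the closed ball of radius $r$ about $x$, and $i(x,y)$ for the geometric intersection number. The stable length of a mapping class $\f$ is $\tau(\f)=\lim_{K\to\infty} d_S(x,\f^Kx)/K$. It is positive exactly when $\f$ is pseudo-Anosov \cite{MM1}.

Every vertex of $C(S)$ has infinite valency, so $d_S(a,b)$ cannot be found by searching outwards from $a$. The finiteness theorems for tight geodesics get around this, at a cost which is at least exponential in $g$. We show that this cost belongs to the curve graph and not to the method: the distance problem is NP-complete (Theorem \ref{complexity}). The reason is that a geodesic can carry about $g/11$ bits of information over an arbitrary distance, and can compute with them. To say this precisely, we first fix a model of computation. Put $[m]=\{1,\dots,m\}$.

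\begin{definition}[Programs]\label{program}
A \emph{state} is an element $x\in\{0,1\}^m$. An \emph{instruction} is a tuple $I=(J;t_1,\dots,t_q)$ with $1\leq q\leq 3$, where $J\subseteq[m]$ and each $t_s$ is a $\{0,1\}$-valued function on a subset of $[m]$ containing $J$. The instruction \emph{allows the move} $x\xrightarrow{s}x'$ if $x'$ agrees with $x$ outside $J$ and $x'$ extends $t_s$.

A \emph{program} is a sequence of instructions $I_1,\dots,I_n$, which we extend periodically. We write $J_j$ for the first entry of $I_j$. A \emph{$K$-run from $x$ to $y$} is a sequence of moves
$$x=x^0\xrightarrow{s_1}x^1\xrightarrow{s_2}\cdots\xrightarrow{s_{nK}}x^{nK}$$
such that $I_j$ allows the $j$-th move and $x^{nK}$ agrees with $y$ outside $J_1$. The labels $s_j$ are part of the run.
\end{definition}

Thus an instruction tests some bits and overwrites those in $J$. The bits in $J_1$ play no role in $x$ or $y$.

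\begin{example}\label{examples}
We will use the following instructions.
\begin{enumerate}
\item \emph{Idle}: $J=\emptyset$ and $t_1$ is the empty function.
\item \emph{Clear the bits in $J$}: $t_1$ is the zero function on $J$.
\item \emph{Guess $x_i$}: $J=\{i\}$, $t_1=(x_i=0)$ and $t_2=(x_i=1)$.
\item \emph{Test a clause} with at most three literals: $J=\emptyset$, and $t_s$ makes the $s$-th literal true.
\item \emph{Copy $x_j$ to $x_i$}: $J=\{i\}$, $t_1=(x_i=x_j=0)$ and $t_2=(x_i=x_j=1)$.
\item \emph{Set $x_i$ to the NAND of $x_j$ and $x_k$}: $J=\{i\}$, $t_1=(x_i=1,\,x_j=0)$, $t_2=(x_i=1,\,x_k=0)$ and $t_3=(x_i=0,\,x_j=x_k=1)$.
\end{enumerate}
Let $\Psi$ be a 3-CNF formula with $m$ variables and $r$ clauses. Let $\Pi_\Psi$ be the program which clears all bits, guesses each bit, and then tests each clause. It has $n=1+m+r$ instructions and $J_1=[m]$. It has a $1$-run if and only if $\Psi$ is satisfiable.
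\end{example}

Our main result realizes the runs of a program as geodesics.

\begin{theorem}[Geodesics simulate programs]\label{simulation}
Let $\Pi$ be a program with $n$ instructions on $m\geq2$ bits, and let $g\geq 11m+3$. There are a pseudo-Anosov map $\f$ of $S_g$ and curves $a_x$, indexed by the states, with the following property. For all states $x,y$ and all $K\geq1$,
$$d_S(a_x,\f^Ka_y)\geq 2nK,$$
and the paths of length $2nK$ from $a_x$ to $\f^Ka_y$ are in bijection with the $K$-runs of $\Pi$ from $x$ to $y$.
\end{theorem}

We apply this to the problem of computing $d_S$. Let us first review what is known about that problem.

Masur--Minsky introduced tight geodesics and showed that any two curves are joined by a finite nonempty set of them \cite{MM2}. Bowditch bounded the slices of these sets, that is, their intersections with balls of fixed radius, in terms of the surface alone. He deduced that the mapping class group acts acylindrically and that stable lengths are rational \cite{Bow}.

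Algorithms for $d_S$ were given by Leasure \cite{Lea} and Shackleton \cite{Sha}. Webb \cite{Web2} and Watanabe \cite{Wat} made Bowditch's bound computable. Webb's bound is exponential in the complexity of the surface, and he showed that this is the correct order for tight geodesics. Watanabe's bound comes from a uniform local finiteness property of subsurface projections, and it covers the larger class of weak tight geodesics.

Birman--Margalit--Menasco introduced a third class, the efficient geodesics, and obtained a faster algorithm \cite{BMM}. Bell--Webb compute $d_S$ in polynomial time on each fixed surface \cite{BW}. Baroni gave an algorithm which is polynomial in the genus as well, but which computes $d_S$ only up to multiplicative and additive errors \cite{Bar}.

These results leave open whether the exact distance can be computed in time polynomial in both the curves and the genus. We know of no earlier hardness result for this problem. We use the customary encoding: a surface is given by a triangulation, a curve by its normal coordinates written in binary, and a mapping class as a product of Dehn twists about such curves. Recall that the Exponential Time Hypothesis (ETH) \cite{IP} says that 3-SAT with $m$ variables cannot be decided in time $2^{cm}$ for some $c>0$.

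\begin{theorem}\label{complexity}
Let the surface $S=S_g$ be part of the input.
\begin{enumerate}
\item Given curves $a,b$ and an integer $k$, deciding whether $d_S(a,b)\leq k$ is NP-complete.
\item Assuming ETH, this cannot be decided in time $2^{o(g)}L^{O(1)}$, where $L$ is the length of the input.
\item For each $0<\varepsilon<1$, it is NP-hard to compute $d=d_S(a,b)$ with additive error at most $d^{1-\varepsilon}$.
\item Given a pseudo-Anosov map $\f$ and an integer $k$, deciding whether $\tau(\f)\leq k$ is NP-hard, even if $\tau(\f)$ is known to be an integer.
\item Given $\f,a,b$ and an integer $K$ in binary, computing $d_S(a,\f^Kb)$ is PSPACE-hard.
\end{enumerate}
\end{theorem}

One might hope to improve the bounds on slices by replacing tight geodesics with some better class. Theorem \ref{simulation} rules this out unconditionally for slices of geodesics joining two balls.

\begin{corollary}\label{slices}
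Let $g\geq25$ and $K\geq1$. There is a geodesic of length $4K$ in $C(S_g)$, with endpoints $a,b$ and midpoint $c$, such that the following holds. Let $\mathcal G$ be any family of geodesics containing at least one geodesic between each pair of curves. Then the geodesics in $\mathcal G$ from $N_2(a)$ to $N_2(b)$ pass through at least $2^{\lfloor (g-3)/11\rfloor}$ curves of $N_2(c)$.
\end{corollary}

In \S6 we extend the construction to the distance of a Heegaard splitting, introduced by Hempel \cite{Hem}. Masur--Schleimer gave an algorithm which computes it up to an additive error depending on the genus \cite{MS}. The Heegaard genus of a $3$-manifold is known to be NP-hard to compute \cite{BDS}. We prove

\begin{theorem}\label{hempel}
Given a Heegaard diagram in normal coordinates and an integer $k$, deciding whether the splitting has Hempel distance at most $k$ is NP-hard.
\end{theorem}

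From now on, an effective version of Theorem \ref{simulation} is called Theorem \ref{A}, and Theorem \ref{complexity} is called Theorem \ref{B}.

\section{\textbf{Background}}

This section lists the results that we use without proof.

\subsection{Subsurface projections}

A \emph{subsurface} $Y\subsetneq S$ is compact and connected, and its boundary components are essential in $S$. Each subsurface in this paper is an annulus or has genus at least two. A curve \emph{misses} $Y$ if it can be isotoped off $Y$, and \emph{cuts} $Y$ otherwise. Let $Z(Y)$ be the set of curves that miss $Y$. Every curve in $Z(Y)$ is disjoint from $\partial Y$, and is fixed by every mapping class supported in $Y$.

If $x$ cuts $Y$, its projection $\pi_Y(x)$ is a nonempty subset of the curve graph $C(Y)$; see \cite{MM2}. For curves $x,y$ that cut $Y$, let $d_Y(x,y)$ be the diameter of $\pi_Y(x)\cup\pi_Y(y)$. This satisfies the triangle inequality and is natural under mapping classes. The following estimates are standard \cite{MM2,Hem}.

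\begin{lemma}\label{basic}
There is a universal constant $A$ such that the following hold for curves $x,y$ that cut $Y$.
\begin{enumerate}
\item If $i(x,y)=0$, then $d_Y(x,y)\leq3$. In general $d_Y(x,y)\leq A(1+i(x,y))$.
\item If $Y$ is an annulus and $T$ is the Dehn twist about its core, then $d_Y(x,T^Nx)\geq |N|$.
\end{enumerate}
Moreover, $d_S(x,y)\leq 2\log_2 i(x,y)+2$ for any two curves that intersect.
\end{lemma}

The next theorem is due to Masur--Minsky \cite{MM2}. Webb showed that the constant does not depend on the surface \cite{Web1}.

\begin{theorem}[Bounded Geodesic Image Theorem]\label{BGIT}
There is a universal constant $M$ such that if every vertex of a geodesic from $x$ to $y$ cuts $Y$, then $d_Y(x,y)\leq M$.
\end{theorem}

We also need a supply of pseudo-Anosov maps which move points of $C(Y)$ at a definite rate. For a multicurve $\mu$, let $T_\mu$ be the product of the Dehn twists about its components.

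\begin{theorem}[Penner \cite{Pen}; Gadre--Tsai \cite{GT}]\label{PGT}
Let $Y$ be a subsurface which is not an annulus.
\begin{enumerate}
\item If multicurves $\mu$ and $\nu$ in $Y$ together fill $Y$, then $T_\mu T_\nu^{-1}$ is pseudo-Anosov on $Y$. Parallel components are allowed.
\item There is a universal $\kappa>0$ such that every pseudo-Anosov map of $Y$ has stable length at least $\kappa/\chi(Y)^2$ on $C(Y)$.
\end{enumerate}
\end{theorem}

\subsection{Normal curves and efficient geodesics}

Fix a triangulation of $S$. The \emph{weight} $w(x)$ of a simple closed curve $x$ in general position is the number of points in which it meets the edges. An essential curve can be made normal without increasing its weight. Two normal curves can be drawn so that they cross at most $w(x)w(y)$ times.

\begin{theorem}\label{algorithms}
The following can be done in time polynomial in the number of triangles and the logarithms of the weights.
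\begin{enumerate}
\item Decide whether a normal $1$-manifold is connected and essential \cite{AHT,EN}.
\item Compute $i(x,y)$, and decide whether $x$ and $y$ are isotopic \cite{Lac}.
\item Compute the normal coordinates of $T_y^{\pm1}(x)$, the twist being performed in the complement of the vertices \cite{SSS}.
\end{enumerate}
\end{theorem}

In (3) the new curve has weight at most $w(x)(1+w(y)^2)$. So a product of Dehn twists can be applied to a curve in time polynomial in the total length of the data.

Finally, we use the existence of initially efficient geodesics. On such a geodesic from $a$ to $b$ of length $e$, the vertex following $a$ meets each arc of $b-a$ at most $e-1$ times. We need only the following consequence.

\begin{theorem}[Birman--Margalit--Menasco \cite{BMM}]\label{efficient}
If $d_S(a,b)=e\geq3$, there is a curve $v$ with $d_S(a,v)=1$, $d_S(v,b)=e-1$ and $i(v,b)\leq(e-1)\,i(a,b)$.
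\end{theorem}

\section{\textbf{Outline}}

Here is the form of Theorem \ref{simulation} that we prove.

\begin{thmx}[Effective version of Theorem \ref{simulation}]\label{A}
Let $\Pi$ be a program with $n$ instructions on $m\geq2$ bits, and let $g\geq11m+3$. There are a pseudo-Anosov map $\f$ of $S=S_g$ and curves $a_x$ such that the following hold for all states $x,y$ and all $K\geq1$.
\begin{enumerate}
\item $d_S(a_x,\f^Ka_y)\geq2nK$, and the paths of length $2nK$ from $a_x$ to $\f^Ka_y$ are in bijection with the $K$-runs from $x$ to $y$.
\item $d_S(a_x,a_y)\leq2$, and $a_x=a_y$ if and only if $x$ and $y$ agree outside $J_1$.
\item If $J_1=[m]$, so that all $a_x$ equal one curve $a$, then $d_S(a,\f^Ka)=K\,d_S(a,\f a)$.
\item A triangulation of $S$, an expression of $\f$ as a product of Dehn twists, and the curve $a_x$ for any given $x$ can be computed in time polynomial in $n$ and $g$.
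\end{enumerate}
\end{thmx}

\begin{thmx}[Theorem \ref{complexity}]\label{B}
The distance problem for the curve graph is NP-complete, and statements (2)--(5) of Theorem \ref{complexity} hold.
\end{thmx}

In \S4 we deduce Theorem \ref{B} and Corollary \ref{slices} from Theorem \ref{A}. The only further work is to show that the problem lies in NP.

The proof of Theorem \ref{A}, in \S5, has two parts. The first forces a geodesic to visit prescribed sets $Z(Y_1),Z(Y_2),\dots$ in order. We insert a large map supported in each $Y_i$. By Theorem \ref{BGIT} the geodesic must then contain a curve missing $Y_i$, and the inserted map does not move such curves. This use of Theorem \ref{BGIT} is well known; compare the geodesics of prescribed length built by Ido--Jang--Kobayashi \cite{IJK} and the estimates of Clay--Leininger--Mangahas \cite{CLM}. What matters here is that $Z(Y_i)$ can be a large set, so the geodesic still has choices to make.

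The second part controls these choices. We take $Y_i$ to be the complement of a graph made of rings of parallel edges. A cycle which goes once around a ring spells out a state. Such rings are a familiar device in hardness proofs for disjoint path problems \cite{EIS}. Consecutive graphs cross in such a way that disjointness copies the state from one graph to the next.

The danger is that a pair of parallel edges also forms a curve, which encodes no state. For this reason we never offer two values of a bit within the same ring. The alternatives of an instruction are placed in different rings, and then no unwanted curve can be reached without lengthening the path. See Lemma \ref{moves}.

\section{\textbf{Theorem \ref{A} implies Theorem \ref{B}}}

We begin with the upper bound, which does not depend on Theorem \ref{A}.

\begin{lemma}\label{certificate}
Let $a,b$ be essential normal curves of weight at most $W$, where $W\geq2$. Then $d_S(a,b)=O(\log W)$, and some geodesic from $a$ to $b$ has normal vertices $v_j$ with $\log w(v_j)=O(\log^3W)$.
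\end{lemma}

\begin{proof}
Put $d=d_S(a,b)$. Since $i(a,b)\leq W^2$, Lemma \ref{basic} gives $d=O(\log W)$. Let $v_0=a$, and suppose that $v_j$ has been chosen at distance $e=d-j\geq2$ from $b$.

Exchanging the two sides of an innermost bigon of $v_j\cup b$ changes neither the isotopy classes nor the total weight. So we may put $v_j$ and $b$ in minimal position with total weight at most $w(v_j)+W$. Each boundary component of a thin neighborhood of $v_j\cup b$ then has weight at most $2(w(v_j)+W)$.

\underline{Case 1, $e=2$}: The curves $v_j$ and $b$ intersect and do not fill. So one of these boundary components is essential, and we take it as $v_{j+1}$.

\underline{Case 2, $e\geq3$}: Choose $v_{j+1}$ by Theorem \ref{efficient}, so that $i(v_{j+1},b)\leq d\cdot i(v_j,b)$. Draw it disjoint from $v_j$ and in minimal position with $b$. The complementary regions of $v_j\cup b$ are disks, and $v_{j+1}$ meets them in a total of $i(v_{j+1},b)$ arcs. In each disk, push the arcs into a collar of the boundary, away from a point that they miss. The curve stays embedded, and
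$$w(v_{j+1})\leq 2\,i(v_{j+1},b)\,(w(v_j)+W).$$

As long as Case 2 applies, we have $i(v_j,b)\leq d^{\,j}W^2$, whose logarithm is $O(\log^2W)$. So each of the $O(\log W)$ steps increases $\log(w(v_j)+W)$ by $O(\log^2W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, assuming Theorem \ref{A}]
By Lemma \ref{certificate}, if $d_S(a,b)\leq k$ then there is a path of length at most $k$ from $a$ to $b$ whose description has polynomial size. By Theorem \ref{algorithms}, such a path can be checked in polynomial time. So the problem in (1) lies in NP.

Let $\Psi$ be a 3-CNF formula with $m\geq2$ variables. Apply Theorem \ref{A} to the program $\Pi_\Psi$ of Example \ref{examples}, with $g=11m+3$. Since $J_1=[m]$, we obtain one curve $a$ and a pseudo-Anosov map $\f$, and
\begin{equation}\label{gap}
d_S(a,\f^Ka)
\begin{cases}
=2nK & \text{if $\Psi$ is satisfiable,}\\
\geq(2n+1)K & \text{otherwise.}
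\end{cases}
\end{equation}
The normal coordinates of $\f^Ka$ can be computed in time polynomial in $K$ and the size of $\Psi$.

\underline{Statements (1) and (2)}: Take $b=\f a$ and $k=2n$. By (\ref{gap}) this is a polynomial-time reduction from 3-SAT, which proves (1). The genus is $11m+3$ and the input length is polynomial in the size of $\Psi$, which proves (2).

\underline{Statement (3)}: Take $b=\f^Ka$, where $K$ is the least integer greater than $(4n+2)^{1/\varepsilon}$. For fixed $\varepsilon$ this is polynomial in $n$, and $((2n+1)K)^{1-\varepsilon}<K/2$. The function $d-d^{1-\varepsilon}$ is increasing for $d\geq1$. So an estimate with the stated error is less than $2nK+K/2$ if $\Psi$ is satisfiable, and greater than $2nK+K/2$ otherwise.

\underline{Statement (4)}: By Theorem \ref{A}(3), $\tau(\f)=d_S(a,\f a)$. This is an integer, and it is at most $2n$ exactly when $\Psi$ is satisfiable.

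\underline{Statement (5)}: Consider a Boolean circuit computing a map $F\colon\{0,1\}^l\to\{0,1\}^l$, states $x,y$, and an integer $K\geq 1$ in binary. Deciding whether $F^K(x)=y$ is PSPACE-hard, since $F$ can be one step of a Turing machine with a polynomially bounded tape.

Build the circuit from NAND gates, and add one bit for each gate. Consider the program which idles, evaluates the gates in order, copies the outputs to the first $l$ bits, and clears the added bits. It has $J_1=\emptyset$, and it has a $K$-run from $(x,0)$ to $(y,0)$ exactly when $F^K(x)=y$. By Theorem \ref{A}(1), this happens exactly when $d_S(a_{(x,0)},\f^Ka_{(y,0)})=2nK$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slices}, assuming Theorem \ref{A}]
Let $m=\lfloor(g-3)/11\rfloor$, and apply Theorem \ref{A} to the program consisting of one idle instruction. For each state $x$ and each $j\geq1$ there is exactly one $j$-run from $x$ to $x$. So $d_S(a_x,\f^ja_x)=2j$, and the geodesic joining these curves is unique. In particular, the geodesic from $a_x$ to $\f^{2K}a_x$ belongs to $\mathcal G$, and its midpoint is $\f^Ka_x$.

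Put $a=a_0$, $b=\f^{2K}a_0$ and $c=\f^Ka_0$. By Theorem \ref{A}(2), these $2^m$ geodesics join $N_2(a)$ to $N_2(b)$, and their midpoints are distinct curves of $N_2(c)$.
\end{proof}

\section{\textbf{The proof of Theorem \ref{A}}}

We first explain how to force a geodesic through prescribed sets.

\begin{definition}
A \emph{chain} consists of subsurfaces $Y_1,\dots,Y_t$ and nonempty sets of curves $Z_0,\dots,Z_{t+1}$ such that, for $1\leq i\leq t$, we have $Z_i=Z(Y_i)$ and every curve in $Z_{i-1}\cup Z_{i+1}$ cuts $Y_i$.
\end{definition}

Note that consecutive sets $Z_i$ in a chain are disjoint.

\begin{lemma}\label{force}
Suppose that a chain satisfies $d_{Y_i}(z,z')>2M$ for all $1\leq i\leq t$, $z\in Z_{i-1}$ and $z'\in Z_{i+1}$. Then every geodesic from a curve in $Z_0$ to a curve in $Z_{t+1}$ passes through $Z_1,\dots,Z_t$ in this order.
\end{lemma}

\begin{proof}
Fix $z\in Z_0$. We claim that, for $1\leq j\leq t$, the curve $z$ cuts $Y_j$ and $d_{Y_j}(z,z')>M$ for all $z'\in Z_{j+1}$. By Theorem \ref{BGIT}, the claim for $j$ implies
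\begin{center}
$(*_j)$\quad every geodesic from $z$ to a curve in $Z_{j+1}$ has a vertex in $Z_j$.
\end{center}
To obtain the lemma, apply $(*_t)$ to the given geodesic, then apply $(*_{t-1})$ to the initial segment ending at the vertex just found, and so on.

\emph{Proof of the claim.} We use induction on $j$.

\underline{Base case, $j=1$}: This is part of the hypothesis.

\underline{Inductive step, $j>1$}: Let $c$ be a boundary component of $Y_{j-1}$, so that $c\in Z_{j-1}$. Let $\sigma$ be a geodesic from $z$ to $c$. Suppose that some vertex $y$ of $\sigma$ lies in $Z_j$. By $(*_{j-1})$, the segment of $\sigma$ from $z$ to $y$ has a vertex $y'\in Z_{j-1}$. Since $Z_{j-1}\cap Z_j=\emptyset$, the vertex $y$ lies strictly between $y'$ and $c$ on $\sigma$. Hence $d_S(y',c)\geq2$. This is impossible, because $y'$ misses $Y_{j-1}$ and so is disjoint from $c$.

Thus every vertex of $\sigma$ cuts $Y_j$, including $z$. Theorem \ref{BGIT} gives $d_{Y_j}(z,c)\leq M$. For $z'\in Z_{j+1}$ we conclude that
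$$d_{Y_j}(z,z')\geq d_{Y_j}(c,z')-d_{Y_j}(c,z)>2M-M=M.\qedhere$$
\end{proof}

A chain can be twisted so that Lemma \ref{force} applies, without changing the distances between consecutive sets.

\begin{proposition}\label{twist}
Given a chain, let $f_i$ be a mapping class supported in $Y_i$ such that
\begin{equation}\label{large}
d_{Y_i}(z,f_iz')>2M\quad\text{for all }z\in Z_{i-1}\text{ and }z'\in Z_{i+1}.
\end{equation}
Put $h_i=f_1\cdots f_i$, with $h_0$ the identity. Then for $u_0\in Z_0$ and $u_{t+1}\in Z_{t+1}$,
$$d_S(u_0,h_tu_{t+1})=\min\Big\{\sum_{i=0}^{t}d_S(u_i,u_{i+1})\ \Big|\ u_i\in Z_i\text{ for }1\leq i\leq t\Big\}.$$
Moreover, every geodesic from $u_0$ to $h_tu_{t+1}$ passes in order through $h_1u_1,\dots,h_tu_t$ for some minimizing sequence.
\end{proposition}

\begin{proof}
The map $f_i$ preserves $Y_i$ and fixes each curve of $Z_i$. For $1\leq i\leq t$ and $u_i\in Z_i$, put
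$$Y_i'=h_iY_i=h_{i-1}Y_i,\qquad u_i'=h_iu_i=h_{i-1}u_i.$$
Also put $u_0'=u_0$ and $u_{t+1}'=h_tu_{t+1}$. Let $Z_i'$ be the image of $Z_i$ under $u_i\mapsto u_i'$. Then
$$(Z_{i-1}',\,Y_i',\,Z_{i+1}')=h_{i-1}(Z_{i-1},\,Y_i,\,f_iZ_{i+1}).$$
So the primed objects form a chain, and by (\ref{large}) it satisfies the hypothesis of Lemma \ref{force}. For $0\leq i\leq t$ we have $(u_i',u_{i+1}')=h_i(u_i,u_{i+1})$, and hence $d_S(u_i',u_{i+1}')=d_S(u_i,u_{i+1})$.

By the triangle inequality, $d_S(u_0',u_{t+1}')$ is at most each of the sums. By Lemma \ref{force}, any geodesic realizes one of them.
\end{proof}

Next we check that suitable maps $f_i$ can be written down quickly.

\begin{lemma}\label{maps}
Let $Y$ be a non-annular subsurface which is a subcomplex of a triangulation of $S$ with $s$ triangles, and let $D\geq0$ be an integer. In time polynomial in $s$ and $D$ one can find
\begin{enumerate}
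\item a pants decomposition $\mu$ of $Y$, of weight polynomial in $s$; and
\item a product $f$ of Dehn twists supported in $Y$, such that $d_Y(z,fz')>2M$ whenever $z,z'$ cut $Y$ and $d_Y(z,z')\leq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Collapse $Y$ onto a subgraph of its $1$-skeleton, and choose a spanning tree of this graph. This presents $Y$ as a disk with at most $3s$ bands. Let $B_j$ be the union of the disk and the first $j$ bands, thickened slightly so that $B_j$ lies in the interior of $B_{j+1}$. The region between $B_j$ and $B_{j+1}$ consists of annuli and one pair of pants. Deleting the trivial, peripheral and repeated curves from $\bigcup_j\partial B_j$ therefore leaves a pants decomposition $\mu$. Each $\partial B_j$ runs at most twice along each edge of the graph, so the weight is polynomial.

In each pair of pants, draw disjoint essential arcs with two endpoints on every boundary circle that belongs to $\mu$, and none on $\partial Y$.
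\begin{itemize}
\item If three circles belong to $\mu$, draw one arc between each two of them.
\item If two circles belong to $\mu$, draw two parallel arcs between them.
\item If one circle belongs to $\mu$, draw one arc separating the other two.
\end{itemize}
This takes a bounded number of path searches in each pair of pants, so the arcs have polynomial weight. Join their endpoints across $\mu$ to obtain a multicurve $\nu$. It forms no bigons with $\mu$, and the complementary regions of $\mu\cup\nu$ in $Y$ are disks and peripheral annuli. So $\mu$ and $\nu$ fill $Y$.

By Theorem \ref{PGT}, $\psi=T_\mu T_\nu^{-1}$ has stable length at least $\kappa/\chi(Y)^2$ on $C(Y)$. Let $f=\psi^N$, where $N$ is the least integer with $N\kappa/\chi(Y)^2>2M+D$. Then $f$ moves every vertex of $C(Y)$ by more than $2M+D$. Hence
$$d_Y(z,fz')\geq d_Y(z',fz')-d_Y(z,z')>2M.\qedhere$$
\end{proof}

We now construct the surface. Fix $m\geq2$ and $g\geq11m+3$.

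A \emph{ring} is a graph with $m$ vertices arranged in a circle, in which the $i$-th vertex is joined to the next by a set of parallel edges, called the $i$-th \emph{bundle}. Let $P$ be a ring whose $i$-th bundle consists of three edges
$$p(i,0),\quad p(i,1),\quad p(i,*).$$
Let $Q=Q^1\sqcup Q^2\sqcup Q^3$, where $Q^s$ is a ring whose $i$-th bundle consists of two edges
$$q^s(i,0),\quad q^s(i,1).$$
For all $i$, $s$ and $e\in\{0,1\}$, identify an interior point of $p(i,e)$ with an interior point of $q^s(i,1-e)$, using different points for different identifications. We say that these two edges \emph{cross}. The edges $p(i,*)$ cross nothing. The result is a connected graph $\Gamma$ with
$$\chi(\Gamma)=-2m-3m-6m=-11m.$$

Thicken $\Gamma$ to an oriented surface $\Sigma$, so that the half-edges of $P$ and $Q$ alternate around each crossing point. The other cyclic orders are arbitrary. The number $\beta$ of boundary components of $\Sigma$ is at most $2-\chi(\Sigma)=11m+2$. Form $S$ by gluing to $\Sigma$ a \emph{connected} orientable surface $X$ with $\beta$ boundary components and genus at least two. If $X$ has genus two, then
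$$\chi(S)=-11m-2-\beta\geq-22m-4,$$
so $S$ has genus at most $11m+3$. We choose the genus of $X$ so that $S$ has genus $g$.

Neither $\Sigma$ nor $X$ is a disk or an annulus. So $\Sigma$ is $\pi_1$-injective, essential loops in $\Sigma$ are freely homotopic in $S$ only if they are freely homotopic in $\Sigma$, and their intersection numbers can be computed in $\Sigma$.

Let $R$ be a subgraph of $P$ or of $Q$, each component of which contains a cycle. A curve is \emph{carried} by $R$ if it can be isotoped into a regular neighborhood of $R$. Such a curve is represented by a unique cyclically reduced edge loop in $R$, up to orientation and starting point. Its \emph{support} is the set of edges on that loop.

Let $Y(R)$ be the complement of an open regular neighborhood of $R$. The set $S-\Gamma$ is connected, since it is homeomorphic to the interior of $X$, and it is dense in $S-R$. So $Y(R)$ is connected. It has genus at least two, and $Z(Y(R))$ is the set of curves carried by $R$.

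\begin{lemma}\label{cross}
Let $u$ be carried by $P$ and let $v$ be carried by $Q$. Then $u\neq v$. If an edge in the support of $u$ crosses an edge in the support of $v$, then $d_S(u,v)=2$. Otherwise $d_S(u,v)=1$.
\end{lemma}

\begin{proof}
The two curves are represented by different cyclically reduced loops in $\Gamma$, so $u\neq v$. If the supports do not cross, they have disjoint neighborhoods, and $d_S(u,v)=1$.

Suppose that the supports cross at a point. Lift the two loops to lines through one lift of that point in the universal cover of $\Sigma$, which is a thickened tree. One line uses the two half-edges of $P$ at that point, and the other uses the two half-edges of $Q$. These alternate, so the ends of the lines are linked and $i(u,v)>0$. Both curves are disjoint from the curves in $X$, so $d_S(u,v)=2$.
\end{proof}

We associate subgraphs to an instruction $I=(J;t_1,\dots,t_q)$.
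\begin{itemize}
\item $P(J)\subseteq P$ consists of the edges $p(i,*)$ for $i\in J$, and the edges $p(i,0)$ and $p(i,1)$ for $i\notin J$.
\item $Q(I)\subseteq Q^1\sqcup\dots\sqcup Q^q$ is obtained by deleting the edge $q^s(i,1-t_s(i))$ whenever $t_s(i)$ is defined.
\end{itemize}
We also associate cycles to a state $x$.
\begin{itemize}
\item $a(J,x)\subseteq P(J)$ uses $p(i,*)$ for $i\in J$, and $p(i,x_i)$ for $i\notin J$.
\item $b(s,x)\subseteq Q^s$ uses $q^s(i,x_i)$ for all $i$.
\end{itemize}
Distinct cycles are distinct curves. The next lemma says that disjointness carries out the instruction.

\begin{lemma}\label{moves}
Let $I=(J;t_1,\dots,t_q)$ be an instruction, let $J'\subseteq[m]$, and let $x,x'$ be states.
\begin{enumerate}
\item The curves carried by $Q(I)$ and disjoint from $a(J,x)$ are exactly the curves $b(s,y)$ for which $I$ allows the move $x\xrightarrow{s}y$.
\item The only curve carried by $P(J')$ and disjoint from $b(s,x')$ is $a(J',x')$.
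\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{cross}, we must find the curves carried by those edges of $Q(I)$ which do not cross $a(J,x)$. Fix $s\leq q$, and consider the $i$-th bundle of $Q^s$.

If $i\in J$, then $t_s(i)$ is defined. The only edge of this bundle in $Q(I)$ is $q^s(i,t_s(i))$, and it does not cross $a(J,x)$. If $i\notin J$, then $a(J,x)$ crosses $q^s(i,1-x_i)$. So only $q^s(i,x_i)$ can remain, and it belongs to $Q(I)$ unless $t_s(i)=1-x_i$.

Thus at most one edge remains in each bundle. If some bundle has no remaining edge, what is left of $Q^s$ is a forest and carries no curve. Otherwise it is a single cycle $b(s,y)$, where $y$ agrees with $x$ outside $J$ and extends $t_s$. This case occurs exactly when such a state $y$ exists.

(2) The edges of $P(J')$ that do not cross $b(s,x')$ are $p(i,*)$ for $i\in J'$ and $p(i,x'_i)$ for $i\notin J'$. They form the cycle $a(J',x')$.
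\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Pi=(I_1,\dots,I_n)$. Define a sequence of graphs of period $2n$ by
$$R_{2j-2}=P(J_j),\qquad R_{2j-1}=Q(I_j)\qquad(j\geq1).$$
Put $Y_i=Y(R_i)$, $Z_i=Z(Y_i)$ and $a_x=a(J_1,x)\in Z_0$. The curves $a_x$ are all disjoint from the curves in $X$, and they are distinct exactly when the cycles are. This proves (2).

The graphs $R_i$ lie alternately in $P$ and in $Q$. By Lemma \ref{cross}, no curve lies in both $Z_i$ and $Z_{i+1}$. So for every $t$, the subsurfaces $Y_1,\dots,Y_t$ and the sets $Z_0,\dots,Z_{t+1}$ form a chain.

\underline{The map $\f$, and statement (4)}: Our description of $S$ gives a triangulation of size polynomial in $g$, with $\Gamma$ in the $1$-skeleton. After two barycentric subdivisions, each $Y_i$ is a subcomplex. The curves $a_x$ and the components of $\partial Y_i$ then have polynomial weight.

Choose a component $c_i$ of $\partial Y_i$, periodically in $i$. Every curve of $Z_i$ is disjoint from $c_i$. So by Lemma \ref{basic}, for $z\in Z_{i-1}$ and $z'\in Z_{i+1}$,
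$$d_{Y_i}(z,z')\leq 6+A\big(1+i(c_{i-1},c_{i+1})\big),$$
and this is bounded by a polynomial in $g$. Lemma \ref{maps} therefore provides, in polynomial time, maps $f_1,\dots,f_{2n}$ satisfying (\ref{large}). Extend them periodically and put
$$\f=f_1\cdots f_{2n}.$$
This proves (4).

\underline{Statement (1)}: Let $t=2nK-1$. Since $f_{2nK}$ fixes $a_y\in Z_{2nK}$, we have $\f^Ka_y=h_ta_y$. Proposition \ref{twist} gives
\begin{equation}\label{formula}
d_S(a_x,\f^Ka_y)=\min\Big\{\sum_{i=0}^{2nK-1}d_S(u_i,u_{i+1})\ \Big|\ u_i\in Z_i,\ u_0=a_x,\ u_{2nK}=a_y\Big\}.
\end{equation}
Every term of the sum is at least $1$, so the distance is at least $2nK$. In particular $\tau(\f)\geq2n$, and $\f$ is pseudo-Anosov.

By Proposition \ref{twist}, the paths of length $2nK$ from $a_x$ to $\f^Ka_y$ are exactly the sequences $(h_iu_i)$, where $(u_i)$ is as in (\ref{formula}) and consecutive curves $u_i$ are disjoint. Start from $u_0=a(J_1,x)$ and apply the two parts of Lemma \ref{moves} alternately. This shows that such sequences are exactly those of the form
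$$u_{2j-1}=b(s_j,x^j),\qquad u_{2j}=a(J_{j+1},x^j)\qquad(1\leq j\leq nK),$$
where $x=x^0\xrightarrow{s_1}x^1\xrightarrow{s_2}\cdots\xrightarrow{s_{nK}}x^{nK}$ is a sequence of allowed moves and $a(J_1,x^{nK})=a_y$. The last condition says that $x^{nK}$ agrees with $y$ outside $J_1$. The curve $b(s_j,x^j)$ determines $s_j$ and $x^j$, so we have a bijection with the $K$-runs from $x$ to $y$.

\underline{Statement (3)}: If $J_1=[m]$, then $R_0$ is a single cycle, so $Z_{2nj}=\{a\}$ for all $j$. The minimum in (\ref{formula}) is then a sum of $K$ copies of the minimum for $K=1$.
\end{proof}

\section{\textbf{Heegaard splittings}}

Let $\mu$ be a pants decomposition of $S$. It determines a handlebody $V(\mu)$ with boundary $S$, in which the curves of $\mu$ bound disks. Let $\D(\mu)$ be the set of curves that bound disks in $V(\mu)$.

\begin{definition}[\cite{Hem}]
A pair $(\mu,\mu')$ of pants decompositions is a \emph{Heegaard diagram} for the splitting $V(\mu)\cup_SV(\mu')$. The \emph{Hempel distance} of the splitting is
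$$\min\{d_S(z,z')\mid z\in\D(\mu),\ z'\in\D(\mu')\}.$$
\end{definition}

To prove Theorem \ref{hempel}, we attach the set $\D(\mu)$ to both ends of the chain from \S5. For this we need a subsurface to which $\D(\mu)$ has bounded projection. Bounds of this kind for annuli appear in \cite{MS}. The case that we need follows from the classical argument with waves and seams, which we include. A \emph{seam} in a pair of pants is an arc joining two different boundary circles.

\begin{lemma}\label{seams}
Let $\mu$ be a pants decomposition of $S$, and let $a\in\mu$. In time polynomial in the size of the triangulation and the weight of $\mu$, one can find a curve $\g$ with $i(a,\g)=2$ and the following property. If $Y_\g$ is the annulus with core $\g$, then every $z\in\D(\mu)$ cuts $Y_\g$ and satisfies $d_{Y_\g}(z,a)\leq3$.
\end{lemma}

\begin{proof}
Draw three disjoint seams in each pair of pants, one between each two boundary circles, and join their endpoints across $\mu$. The result is a multicurve which meets each curve of $\mu$ twice and forms no bigons with $\mu$.

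Suppose that on every curve of $\mu$ the two intersection points lie on the same component. Then the three seams in each pair of pants lie on one component, and so the multicurve is connected. Otherwise, some curve of $\mu$ meets two different components. Shifting the matching of endpoints across that curve by a half turn merges them. After at most $|\mu|$ shifts we obtain a single curve $\g$.

Let $z\in\D(\mu)$. If $z\in\mu$, the conclusion follows from Lemma \ref{basic}. Otherwise $z$ intersects $\mu$. Use geodesic representatives in a hyperbolic metric. We may assume that the disk bounded by $z$ meets the disks bounded by $\mu$ in arcs. An outermost arc shows that $z$ contains an essential arc in some pair of pants $U$ with both endpoints on one boundary circle. This arc separates the other two circles, so it crosses the seam of $\g$ that joins them. In particular $z$ cuts $Y_\g$.

Lift this crossing to the hyperbolic plane. We obtain lines $\tilde z$ and $\tilde\g$ that cross in a lift $\tilde U$ of $U$. The line $\tilde\g$ enters and leaves $\tilde U$ through boundary lines $L_1,L_2$, and $\tilde z$ does so through boundary lines $L_3,L_4$. The lines $L_3,L_4$ differ from $L_1,L_2$, since they cover a different boundary circle of $U$.

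Now $\tilde z$ lies in the union of $\tilde U$ and the half-planes behind $L_3$ and $L_4$. Every lift of $a$ that crosses $\tilde\g$ lies in the closed half-plane behind $L_1$ or $L_2$, and is therefore disjoint from $\tilde z$. So in the annular cover associated to $\g$, one arc of $\pi_{Y_\g}(z)$ is disjoint from all arcs of $\pi_{Y_\g}(a)$. The arcs of $\pi_{Y_\g}(z)$ are pairwise disjoint, and so $d_{Y_\g}(z,a)\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hempel}]
Given a 3-CNF formula $\Psi$, take $S$, $a$, $\f$ and $Y_0,\dots,Y_{2n}$ from the proof of Theorem \ref{A} for the program $\Pi_\Psi$. Here $Y_0=Y_{2n}$ is the complement of $a$, and $Z_0=Z_{2n}=\{a\}$. Using Lemma \ref{maps}(1) for $Y_0$, extend $a$ to a pants decomposition $\mu$ of $S$. Let $\g$ be given by Lemma \ref{seams}. Consider the subsurfaces and sets
$$\begin{array}{cccccccc}
 & Y_\g, & Y_0, & Y_1, & \dots, & Y_{2n}, & Y_\g, & \\
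\D(\mu), & Z(Y_\g), & Z_0, & Z_1, & \dots, & Z_{2n}, & Z(Y_\g), & \D(\mu).
\end{array}$$
They form a chain, because every curve of $\D(\mu)$, including $a$, cuts $Y_\g$.

We choose maps satisfying (\ref{large}). For each copy of $Y_\g$, Lemmas \ref{basic} and \ref{seams} show that any power $T_\g^N$ with $N>2M+3$ will do. For the other subsurfaces we use Lemma \ref{maps} as before, noting that every curve of $Z(Y_\g)$ is disjoint from $\g$. Let $h$ be the product of these maps, in order. The diagram $(\mu,h\mu)$ can be computed in polynomial time, and $\D(h\mu)=h\D(\mu)$.

By Proposition \ref{twist}, the Hempel distance of this diagram is the least total length of a sequence of curves with one term in each set of the chain. Such a sequence passes through $a$ at $Z_0$ and at $Z_{2n}$. By (\ref{formula}), the least length of the part in between is $d_S(a,\f a)$.

Each of the two outer parts has length at least $2$. Since $i(a,\g)=2$ and $g\geq2$, the curves $a$ and $\g$ do not fill $S$. So some curve $u$ is disjoint from both, and the sequence $a,u,a$ realizes length $2$. The Hempel distance is therefore $d_S(a,\f a)+4$. By (\ref{gap}), it is at most $2n+4$ exactly when $\Psi$ is satisfiable.
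\end{proof}

\begin{remark}
In our reductions the distance $k$ grows with the formula. By Lemma \ref{basic} the curves must then have exponentially large intersection number, so it matters that coordinates are written in binary. We also do not claim that the problems in Theorem \ref{complexity}(4) and Theorem \ref{hempel} lie in NP.
\end{remark}

We close with two questions. The first asks for an algorithm matching Theorem \ref{complexity}(2). Webb's bound on slices \cite{Web2} has the right order of growth for this.

\begin{question}
Can $d_S(a,b)$ be computed in time $2^{O(g)}L^{O(1)}$, where $L$ is the length of the input?
\end{question}

The second concerns two regimes that our reductions do not reach.

\begin{question}
For fixed $k\geq3$, can one decide whether $d_S(a,b)\leq k$ in time polynomial in the genus and the length of the input? For fixed $\varepsilon>0$, can $d_S(a,b)$ be approximated within a factor $1+\varepsilon$ in such time?
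\end{question}

\end{document}
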